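\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\pr}{pr}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
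\newcommand{\fu}{\mathfrak u}
\newcommand{\dd}{\mathbf d}

\title{An asymptotic form of Higman's $k(U_n(q))$ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Higman conjectured that the class number of the unitriangular group $U_n(q)$ is a polynomial in $q$. This is known for $n\le16$. We prove that for all large $n$ the class number equals an explicit polynomial up to a relative error $q^{-cn}$, uniformly in $q$. In particular it is $q^{n^2/12+O(n)}$, which closes the gap in Higman's bounds of 1960. We also find its leading term in $q$ for every $n$, as conjectured by Vera-L\'opez and Arregi and by Lim. The proofs reduce the count to vector bundles on the weighted projective line of type $(2,3,6)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $U_n(q)$ be the group of unipotent upper triangular $n\times n$ matrices over $\F_q$, and write $k(G)$ for the class number of a finite group $G$. The following problem goes back to \cite{Hig}.

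\begin{conj}[Higman]\label{conj}
For each $n$, the number $k(U_n(q))$ is a polynomial in $q$.
\end{conj}

Computer calculations confirm this for $n\le13$ (Vera-L\'opez and Arregi \cite{VA2}) and for $n\le16$ (Pak and Soffer \cite{PS}). For general $n$, even the order of magnitude has been unknown. Higman showed that $\log_qk(U_n(q))$ lies asymptotically between $n^2/12$ and $n^2/4$, and the lower bound was conjectured to be the truth (see \S\ref{ss:history}).

We show that Conjecture~\ref{conj} holds for all large $n$ up to an exponentially small relative error. Let $\gamma_m(n)$ be the number of chains of subspaces $0=F_0\subseteq\dots\subseteq F_m=\F_q^n$. It is a sum of $q$-multinomial coefficients. Put
\[
\nu(n)=\Big\lfloor\frac{n(n+6)}{12}\Big\rfloor,\qquad
\Phi_n(q)=\frac n6\cdot\frac{\gamma_2(n)\,\gamma_3(n)}{(q-1)(q^2-1)\cdots(q^{n-1}-1)}\,.
\]

\begin{thm}\label{thm:main}
There are absolute constants $c>0$ and $n_0$ such that, for all $n\ge n_0$ and all prime powers $q$,
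\[\bigl|\,k(U_n(q))-\Phi_n(q)\,\bigr|\le q^{\nu(n)-cn}.\]
\end{thm}

The rational function $\Phi_n$ has degree $\nu(n)$. So, as $q\to\infty$, the class number agrees with the polynomial part of $\Phi_n$ in all terms of degree above $\nu(n)-cn$. The theorem applies equally when $q$ is fixed. Letting $n\to\infty$ in the $q$-multinomial coefficients gives the following.

\begin{cor}
For fixed $q$ and $n\to\infty$,
\[
k(U_n(q))\sim\frac{\theta_2\,\theta_3}{6\prod_{i\ge1}(1-q^{-i})^4}\;n\,q^{n(n+6)/12},
\qquad\text{where}\quad
\theta_m=\sum_{\substack{v\in\mathbb Z^m\\ v_1+\dots+v_m=n}}q^{-\frac12\sum_i(v_i-n/m)^2}.
\]
\end{cor}

Note that $\theta_m$ depends only on $q$ and on $n$ modulo $m$. Our next two results hold for every $n$.

\begin{thm}\label{thm:bounds}
For all $n\ge1$ and all $q$, we have \ $q^{\nu(n)}\le k(U_n(q))\le e^{5n^{2/3}}q^{\nu(n)}$.
\end{thm}

\begin{thm}\label{thm:lead}
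For all $n\ge1$, we have $k(U_n(q))=K_n\,q^{\nu(n)}+O_n(q^{\nu(n)-1})$, where $K_7=8$ and $K_n=n/\gcd(n,6)$ for $n\ne7$.
\end{thm}

The degree $\nu(n)$ was conjectured in \cite{VA2}, and the coefficient $K_n$ by Lim \cite{Lim}. Both were previously known for $n\le16$. Our results are asymptotic, and we do not prove or disprove exact polynomiality for any $n\ge17$ (see \S\ref{ss:open}).

The method is to cut the matrices into six blocks. The interaction between the blocks is then described by vector bundles on a weighted projective line, and these are completely classified. What happens inside the blocks is controlled by an inequality for random flags.

Section~\ref{sec:defs} fixes notation, and Section~\ref{sec:bundles} collects what we need about bundles. In Section~\ref{sec:formula} we prove an exact formula for $k(U_n(q))$, and in Section~\ref{sec:flags} the inequalities used to estimate it. Theorems~\ref{thm:bounds} and~\ref{thm:lead} are proved in Section~\ref{sec:all}, and Theorem~\ref{thm:main} in Section~\ref{sec:main}. Section~\ref{sec:final} contains final remarks.

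\section{Definitions and notation}\label{sec:defs}

Write $\F=\F_q$. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line. We write $\hom$ for $\dim_\F\Hom$. Orthogonal complements of spaces of matrices refer to the trace form.

For a finite algebra $J$, let $\Comm(J)$ be the number of commuting pairs in $J$. If $J$ is nilpotent, then $k(1+J)=\Comm(J)/|J|$. This is also the number of orbits of $1+J$ on the dual space $J^*$ (see \cite[\S3.2 and \S7.1]{PS}).

Fix $\dd=(d_1,\dots,d_6)$ with sum $n$ and entries differing by at most one. Let $P\subseteq GL_n$ be the block upper triangular group with these block sizes, and let $L=\prod_bGL_{d_b}$ and $U_L=U_n\cap L$. The Lie algebra of $L$ is $\fl=\bigoplus_b\fl_b$, with projections $\pr_b$. For a subspace $\fk\subseteq\fl$, put $\fk_b=\fk\cap\fl_b$.

We denote by $\cF=(\cF_1,\dots,\cF_6)$ a uniformly random tuple of complete flags in the spaces $\F^{d_b}$, and by $\EE$ the expectation over $\cF$. Let $\fn_\cF\subseteq\fl$ be the algebra of elements that are strictly triangular with respect to $\cF$.

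Put $\delta=0$ if $6\mid n$, and $\delta=1$ otherwise. Writing $n=6d+e$ with $0\le e\le5$, we have
\begin{equation}\label{eq:nu}
\nu(n)=3d^2+3d+de+e-\delta=\sum_b\binom{d_b+1}2-\delta,
\qquad \frac{|L|}{|U_L|}=\prod_b\prod_{i=1}^{d_b}(q^i-1).
\end{equation}

\section{Bundles of type $(2,3,6)$}\label{sec:bundles}

\subsection{Basic facts}\label{ss:basic}
A \emph{bundle} $E$ is a vector bundle on the weighted projective line of type $(2,3,6)$ over $\F$ \cite{GL}. Equivalently \cite{Len}, it is a vector bundle $\cV$ on $\PP^1$, with flags $0=F_0\subseteq\dots\subseteq F_p$ of lengths $p=2,3,6$ in the fibres at three rational points. Morphisms preserve the flags. Put
\[
d_{p,b}=\dim F_b/F_{b-1},\qquad
\deg E=6\deg\cV+\sum_{p,b}\tfrac6p(p-b)\,d_{p,b},\qquad \mu E=\deg E/\rk E .
\]
The six quotients of the last flag are the \emph{blocks} $E|_b$, and their dimensions form the \emph{type} of $E$. A line bundle has one nonzero block, whose index is its \emph{weight}. There is a subbundle of full rank $E^-\subset E$, obtained by tensoring with a line bundle of degree $-1$. The quotient $E/E^-$ is a semisimple torsion sheaf with multiplicity spaces $E|_b$. A morphism into $E$ vanishes on all blocks if and only if it factors through $E^-$.

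Put $\bar d_{p,b}=d_{p,b}-\rk E/p$. Since $\frac12+\frac13+\frac16=1$, the Riemann--Roch formula for $\chi=\hom-\dim\Ext^1$ reads
\begin{equation}\label{eq:RR}
\chi(E,E')=\tfrac16\rk E\,\rk E'\,(\mu E'-\mu E)-\sum_p\sum_{b<b'}\bar d_{p,b}\,\bar d'_{p,b'},
\qquad \chi(E,E)=\tfrac12\sum_{p,b}\bar d_{p,b}^{\,2}.
\end{equation}

We use the following classification, due to Geigle and Lenzing \cite{GL} and to Lenzing and Meltzer \cite{LM} (see also \cite[\S7]{BS}).

\begin{enumerate}
\item[(B1)] Indecomposable bundles are semistable. If $X,Y$ are indecomposable and $\mu X<\mu Y$, then $\Hom(Y,X)=0$ and $\hom(X,Y)=\chi(X,Y)$.
\item[(B2)] The semistable bundles of slope $u/v$, in lowest terms, form a category equivalent to that of torsion sheaves. It is a sum of uniserial categories, called \emph{tubes}, with no morphisms between them. For $p=2,3,6$ there is an \emph{exceptional} tube, equivalent to the nilpotent representations of a $p$-cycle. Its $p$ simple objects have rank $6v/p$. For each closed point of $\PP^1\setminus\{0,1,\infty\}$, of degree $f$ say, there is a \emph{homogeneous} tube. Its simple object has rank $6vf$ and endomorphism field $\F_{q^f}$.
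\item[(B3)] An indecomposable $X$ has $\chi(X,X)=1$ if it is exceptional of length not divisible by $p$, and $\chi(X,X)=0$ otherwise. Every class in $K_0$ with positive rank and $\chi=1$ contains exactly one indecomposable.
\end{enumerate}
The equivalences in (B2) are composed of line bundle twists and of the mutation along the Auslander--Reiten orbit of the structure sheaf. These functors commute with extension of scalars, so the classification holds over every finite field.

Homogeneous bundles have all $\bar d_{p,b}=0$. So by \eqref{eq:RR} and (B3), for indecomposable $X,Y$ with $\mu X<\mu Y$,
\begin{equation}\label{eq:hom}
\bigl|\hom(X,Y)-\tfrac16\rk X\rk Y(\mu Y-\mu X)\bigr|\le C,
\end{equation}
and the left side is zero if $X$ or $Y$ is homogeneous. The line bundles of a given integer slope are the six simple objects $\cL_1,\dots,\cL_6$ of one tube, and we index them by weight. Their direct sum also has all $\bar d_{p,b}=0$.

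A \emph{summand} of $E$ always means an indecomposable summand, counted with multiplicity. The \emph{slopes} of $E$ are those of its summands. A \emph{window} is an interval $I=[\mu_0,\mu_0+1)$, and $E$ \emph{lies in $I$} if all its slopes do. If $E$ and $E'$ lie in one window, then $\Hom(E,E'^-)=0$. Hence a morphism $E\to E'$ is determined by its action on the blocks.

\subsection{Counting bundles}
Let $E=\bigoplus X^{m_X}$ with distinct indecomposables $X$, and let $\F_{q^{f_X}}$ be the residue field of $\End X$. Put
\[t(E)=\prod_X(q^{f_X}-1)^{m_X}.\]

\begin{lem}\label{lem:count}
The sum of $1/t(E)$ over the bundles of rank $n$ with slopes in a union of $j\ge1$ windows is at most $e^{5jn^{2/3}}$. For $j=1$ it is at most $(q-1)^{-\delta}e^{5n^{2/3}}$.
\end{lem}

\begin{proof}
If $\delta=1$, then some summand is exceptional. So for both claims it suffices to bound the coefficient of $z^n$ in $\prod_X(1-w_Xz^{\rk X})^{-1}$, where $w_X=1$ for exceptional $X$ and $w_X=1/(q^{f_X}-1)$ otherwise.

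A window contains at most $11r$ exceptional indecomposables of rank $r$. It contains at most $v$ slopes with denominator $v$, and each slope has at most $(q^f-1)/f$ homogeneous tubes of degree $f$. Put $z=e^{-y}$ and use $\sum_rre^{-ry}\le y^{-2}$. The logarithm of the product is at most
\[
\sum_Xw_X\sum_{i\ge1}\frac{z^{i\rk X}}i
\le j\sum_i\frac{11}{i(iy)^2}+j\sum_{i,f,l}\frac1{if(6ifly)^2}<\frac{14j}{y^2},
\]
where $l$ is the length in a tube. So the coefficient is at most $\exp(14j/y^2+ny)$. Take $y=3n^{-1/3}$.
\end{proof}

\subsection{Morphisms supported on one block}
For a space $\cH$ of morphisms, let $\cH_b$ be the subspace of those that vanish on all blocks except the $b$-th.

\begin{lem}\label{lem:single}
Let $X,Y$ be indecomposable, with $g=\mu Y-\mu X\in[0,\frac12]$. Every $\phi\in\Hom(X,Y)_b$ is a sum of morphisms of two kinds:
\begin{enumerate}
\item morphisms that factor through a line bundle of weight $b$ with slope in $[\mu X,\mu Y]$;
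\item only if $g=\frac12$, morphisms that factor through a rank two quotient of $X$ of slope $\mu X$, and also through a rank two subbundle of $Y$ of slope $\mu Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $N$ be a summand of the image of $\phi$, of rank $r$, and let $\tilde N$ be its saturation in $Y$. Put $a=\dim N|_b$. The map $X\to N$ is surjective on blocks, and $\tilde N\to Y$ is injective on blocks. So $N\to\tilde N$ vanishes on all blocks except the $b$-th, and $\deg\tilde N-\deg N\ge r-a$. By semistability,
\[\tfrac12\ge g\ge\mu\tilde N-\mu N\ge1-a/r.\]
Since $\chi(N,N)\le1$ and $\sum_{b'}\bar d_{6,b'}=0$, formula \eqref{eq:RR} gives $(a-r/6)^2\le5/3$. Together with $a\ge r/2$, this leaves only $r=a=1$, or $r=2$ and $a=1$. In the second case all the displayed inequalities are equalities.
\end{proof}

\begin{lem}\label{lem:half}
Let $X,Y$ be indecomposable, of ranks $r\ge2$ and $r'$, with $0<g=|\mu Y-\mu X|\le\frac12$. Let $\cH$ be the space of morphisms from the one of smaller slope to the other. Then
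\[\dim\cH-\sum_b\dim\cH_b\ \ge\ \frac{rr'g}{12}-Cr .\]
If $Y$ is homogeneous, the term $Cr$ can be omitted.
\end{lem}

\begin{proof}
We treat $\mu X<\mu Y$, the other case being symmetric. The interval $[\mu X,\mu Y]$ contains at most one integer. If it contains one, let $\cL_1,\dots,\cL_6$ be the line bundles of that slope. The sum $\sum_b\hom(X,\cL_b)$ equals $r(\mu\cL_1-\mu X)$ if the slopes differ, and is at most $1$ otherwise. In both cases it is at most $r/2$. Also $\hom(\cL_b,Y)\le r'g/6+C$, with no constant if $Y$ is homogeneous. So the morphisms of kind (1) span a space of dimension at most $rr'g/12+Cr$, again with no error term if $Y$ is homogeneous.

Since $Y$ is uniserial, it has at most one rank two subbundle of slope $\mu Y$, and none if it is homogeneous. So the morphisms of kind (2) add at most $2r$ dimensions, and none in the homogeneous case. Now compare with \eqref{eq:hom}.
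\end{proof}

\section{The reduction formula}\label{sec:formula}

\subsection{Statement}
Let $E$ be a bundle of type $\dd$ that lies in a window. Its action on the blocks embeds $\fh=\End E$ in $\fl$. Define
\[Z(E)=\frac{\EE\,\Comm(\fh\cap\fn_\cF)}{|\Aut E|}.\]
The \emph{shift} $E\mapsto E(1)$, defined in \S\ref{ss:graded}, is a line bundle twist that preserves the type and raises slopes by one. Call two bundles \emph{equivalent} if one is obtained from the other by shifting the summands separately. Every equivalence class has exactly one member in each window.

\begin{thm}\label{thm:formula}
For every window $I$,
\[k(U_n(q))=\frac{|L|}{|U_L|}\,\sum_EZ(E),\]
where the sum is over the isomorphism classes of bundles of type $\dd$ that lie in $I$. If two equivalent bundles lie in (possibly different) windows, they have the same value of $Z$.
\end{thm}

\subsection{Bundles as graded spaces}\label{ss:graded}
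The weighted projective line of type $(2,3)$ has as coordinate ring a polynomial ring on two generators, of degrees $2$ and $3$. Every vector bundle on it is a sum $\bigoplus_i\mathcal O(i)\otimes V_i$ \cite{GL}. So a bundle $E$ is given by a graded space $V=\bigoplus V_i$, which is the fibre at the third point, and a flag $F$ of length six in $V$. The flag need not respect the grading. The shift raises the grading by one.

Let $S=\{0,2,3,4,\dots\}$. Let $\fa_j\subseteq\End V$ consist of the maps whose component $V_i\to V_{i'}$ vanishes unless $i'+j-i\in S$. Let $\fp\subseteq\End V$ be the stabilizer of $F$, with nilradical $\fu=\fp^\perp$. The maps of $V$ induced by morphisms $E\to E(j)$ form the space $\fa_j\cap\fp$. Those induced by morphisms $E\to E(j)^-$ form $\fa_j\cap\fu$. For every integer $m$, exactly one of $m$ and $1-m$ lies in $S$. Hence
\begin{equation}\label{eq:dual}
\fa_j^\perp=\fa_{1-j}.
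\end{equation}

Put $\K=\F((s))$, $O=\F[[s]]$ and $A=\F[[s^2,s^3]]$. A \emph{flagged module} is a free $A$-module of rank $n$, with a flag of type $\dd$ in the $\K$-vector space it spans. A bundle $E=(V,F)$ of type $\dd$ defines the flagged module
\[M(E)=(M_V,\,F\otimes\K),\qquad M_V=\bigoplus_is^{-i}A\otimes V_i .\]
We have $\End M_V=\prod_js^j\fa_j$, and equivalent bundles give isomorphic flagged modules.

\begin{lem}\label{lem:graded}
For every window $I=[\mu_0,\mu_0+1)$, the map $E\mapsto M(E)$ is a bijection from the isomorphism classes of bundles of type $\dd$ in $I$ to those of flagged modules.
\end{lem}

\begin{proof}
Let $E,E'$ lie in $I$. The coefficient of $s^j$ in a morphism $M(E)\to M(E')$ comes from a morphism $E\to E'(j)$, so it vanishes for $j<0$. The constant terms of two mutually inverse isomorphisms therefore give $E\cong E'$.

For surjectivity, observe that every flagged module can be presented as $(M_V,\,g(F\otimes\K))$ with $g\in1+s\End(V)[[s]]$. Indeed, we may take $V$ concentrated in a single degree. If this degree is low enough, all slopes of $E=(V,F)$ are below $\mu_0+1$.

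Suppose that some slope is below $\mu_0$. Write $E=E'\oplus E''$, where $E''$ collects the summands of slope below $\mu_0$. After a constant change of basis, $V=V'\oplus V''$ compatibly with both the grading and the flag. The map $\sigma=1\oplus s^{-1}$ fixes $F\otimes\K$ and carries $M_V$ to $M_{V'\oplus V''(1)}$. Moreover $\sigma g\sigma^{-1}=g'u$, where $g'\equiv1\pmod s$, and $u-1$ is a constant map $V'\to V''$. So the same flagged module has a presentation with bundle $(V'\oplus V''(1),uF)$.

This bundle is an extension of $E'$ by $E''(1)$. Its slopes are again below $\mu_0+1$, and its degree is larger than that of $E$. The degree is bounded by $n(\mu_0+1)$, so after finitely many steps $E$ lies in $I$.

Now let $j\ge1$. By \eqref{eq:dual} we have $(\fa_j+\fp)^\perp=\fa_{1-j}\cap\fu$. This space is zero, because $\Hom(E,E(1-j)^-)=0$. So $\fa_j+\fp=\End V$ for all $j\ge1$. By successive approximation, $g$ is the product of an element of $1+\prod_{j\ge1}s^j\fa_j\subseteq\Aut M_V$ and an element that fixes $F\otimes\K$. Hence the flagged module is isomorphic to $M(E)$.
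\end{proof}

\subsection{Proof of Theorem~\ref{thm:formula}}
Let $G=GL_n$, and let $\fb$ be the algebra of upper triangular matrices. Let $B'\subset G(\K)$ be the group of upper triangular matrices whose diagonal entries have leading coefficient $1$. Then $G(\K)=G(O)B'$. The group $G(A)$ is the preimage of $G(\F)$ under reduction modulo $s^2$, and $G(O)\cap B'$ reduces to $U_n\ltimes(1+s\fb)$. So the double cosets correspond to the $U_n$-orbits on $\mathfrak{gl}_n/\fb$, which are the coadjoint orbits. Thus
\[k(U_n(q))=|G(A)\backslash G(\K)/B'|.\]

The set $G(A)\backslash G(\K)/P(\K)$ classifies flagged modules $M$. The number of double cosets of $B'$ above $M$ is
\[N(M)=|\Gamma\backslash L(\K)/(B'\cap L(\K))|,\]
where $\Gamma$ is the image of $\Aut M$ in $L(\K)$. By Lemma~\ref{lem:graded}, both assertions will follow once we show that $N(M(E))=Z(E)\,|L|/|U_L|$ whenever $E$ lies in a window.

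Let $\fh^{(j)}$ be the image of $\fa_j\cap\fp$ in $\fl=\fp/\fu$. By \eqref{eq:dual} we have $(\fa_j\cap\fp)^\perp=\fa_{1-j}+\fu$, so the complement of $\fh^{(j)}$ in $\fl$ is $\fh^{(1-j)}$. Now $\fa_j\cap\fp=0$ for $j<0$, and $\fa_0\cap\fp\cong\fh^{(0)}=\fh$. With $H=\Aut E$, this gives
\[\Gamma=H\cdot\bigl(1+s\,\fh^\perp+s^2\,\fl[[s]]\bigr).\]
Reduce modulo $s^2$ as before. Then $N(M(E))$ is the sum, over $g\in H\backslash L/U_L$, of the number of orbits of $H\cap gU_Lg^{-1}=1+(\fh\cap\fn_\cF)$ on
\[\fl/(\fh^\perp+\fn_\cF^\perp)=(\fh\cap\fn_\cF)^*.\]
Here $\cF$ is the image of the standard flag under $g$. The number of these orbits is $\Comm(\fh\cap\fn_\cF)/|\fh\cap\fn_\cF|$, while the $H$-orbit of $gU_L$ has $|H|/|\fh\cap\fn_\cF|$ elements. Therefore $N(M(E))=|H|^{-1}\sum_{g\in L/U_L}\Comm(\fh\cap\fn_\cF)$, as required. \qed

\section{Random flags}\label{sec:flags}

\subsection{A second moment inequality}
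Let $\fk\subseteq\fl$ be a subspace contained in $\fn_0=\fn_{\cF^0}$, for some tuple of flags $\cF^0$. Put
\[Y(\fk)=\EE\,|\fk\cap\fn_\cF|^2\big/|\fk|.\]

\begin{lem}\label{lem:flags}
The following hold for any number of blocks, of any sizes with sum $n$.
\begin{enumerate}
\item[(a)] $Y(\fk)\le1$ and $\EE\,|\fk\cap\fn_\cF|\le n!$\,.
\item[(b)] $Y(\fk)=O_n(1/q)$, unless $\fk$ is the nilradical of a parabolic subalgebra of $\fl$.
\item[(c)] For every $b$, we have $Y(\fk)^2\le\EE\,|\fk_b\cap\fn_\cF|^2\big/|\pr_b\fk|\le|\fk_b|/|\pr_b\fk|$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\cF^0$ to be standard. Order the $N$ positions $(i,j)$ of $\fn_0$ by increasing $j-i$, breaking ties arbitrarily. The first nonzero position of an element of $\fn_0$ is invariant under conjugation by $U_L$. Let $T$ be the set of first positions of the elements of $\fk$, so that $|T|=\dim\fk$.

For $w$ in the Weyl group of $L$, let $I_w$ be the set of positions of $\fn_0\cap w\fn_0w^{-1}$. The Bruhat cell $U_Lw\cF^0$ has $q^{N-|I_w|}$ points. On this cell $\dim(\fk\cap\fn_\cF)\le|T\cap I_w|$. This gives the second bound in (a), and also
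\begin{equation}\label{eq:cells}
Y(\fk)\le\sum_wq^{-|T\triangle I_w|}\Big/\sum_wq^{-|I_w|}.
\end{equation}

Both sums factor over the blocks, so consider one block, of size $d$. Regard $T$ as a tournament, with $i\to j$ if $(i,j)\in T$ and $j\to i$ otherwise. The sets $I_w$ are then the linear orders, and $|T\triangle I_w|$ counts the edges of $T$ that point backwards in the order. Any $m$ vertices of a tournament have total indegree at least $\binom m2$. So the indegrees are majorized by $(d-1,\dots,1,0)$, and convexity gives
\[\sum_vq^{-\operatorname{indeg}v}\le1+q^{-1}+\dots+q^{1-d}.\]
Split the numerator of \eqref{eq:cells} according to the first vertex of the order, and use induction on $d$. The numerator is at most $\prod_{m\le d}(1+\dots+q^{1-m})$, which equals the denominator. This proves (a).

For (b), the cells with $I_w\ne T$ contribute $O_n(1/q)$. If $I_w=T$, so do the flags in the cell with $\fk\not\subseteq\fn_\cF$. For $\cF=uw\cF^0$, the condition $\fk\subseteq\fn_\cF$ is a system of polynomial equations in $u\in U_L$, of degree bounded in terms of $n$. So it holds either with probability $O_n(1/q)$ or for all $u$. In the second case $\fk=\fn_0\cap w\fn_0w^{-1}$, and this space is normalized by $U_L$. The positive roots outside $I_w$ then form a lower order ideal closed under addition. So they are the positive roots of a standard Levi subalgebra, and $\fk$ is a nilradical.

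For (c), fix $\cF_b$, and write $\fn=\fn_{\cF_b}$ and $\mathfrak m=\pr_b\fk$. The space $\fk'=\{x\in\fk:\pr_bx\in\fn\}$ has size $|\fk|\,|\mathfrak m\cap\fn|/|\mathfrak m|$. Its projection to the other blocks has kernel $\fk_b\cap\fn$. Applying (a) to the image, we see that the conditional expectation of $|\fk\cap\fn_\cF|^2$ is at most $|\fk_b\cap\fn|\,|\fk'|$. Hence
\[Y(\fk)\le\EE\bigl(|\fk_b\cap\fn|\,|\mathfrak m\cap\fn|\bigr)/|\mathfrak m|.\]
Now apply the Cauchy--Schwarz inequality, and then (a) to $\mathfrak m$ and to $\fk_b$.
\end{proof}

\begin{lem}\label{lem:prob}
A nilpotent $d\times d$ matrix of rank $\rho$ is strictly triangular for a random complete flag with probability at most $4d^\rho q^{-\rho\max(d/2,\,d-\rho)}$.
\end{lem}

\begin{proof}
Let $\lambda$ be its Jordan type, and put $a=\frac12(d^2-\sum_i\lambda_i'^2)$. Its conjugacy class has at least $q^{2a}/4$ elements. At most $f^\lambda q^a$ of them are strictly upper triangular, where $f^\lambda$ is the number of standard tableaux of shape $\lambda$ \cite[\S2.3]{Sof}. Since $\lambda'_1=d-\rho$, we have $f^\lambda\le d^\rho$ and $a\ge\rho\max(d/2,d-\rho)$.
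\end{proof}

\subsection{Application to bundles}
For any bundle $E$, the semisimple quotient of $\End E$ is $\prod_XM_{m_X}(\F_{q^{f_X}})$. Let $\fk=\fk(E)$ be the preimage of the strictly upper triangular matrices, and put $h(E)=\dim\fk$. Then $1+\fk$ is a Sylow subgroup of $\Aut E$, with normalizer of order $t(E)|\fk|$. The space $\fk$ is a direct sum of spaces of morphisms between pairs of summands. It contains all morphisms between summands of different slopes.

Suppose now that $E$ has type $\dd$ and lies in a window. Each group $1+(\fh\cap\fn_\cF)$ is contained in one of the $|\Aut E|/(t(E)|\fk|)$ conjugates of $1+\fk$. Therefore
\begin{equation}\label{eq:ZY}
t(E)Z(E)\le\EE\,\Comm(\fk\cap\fn_\cF)/|\fk|\le Y(\fk)\le1 .
\end{equation}
Applying the same argument to the nonzero commuting pairs gives
\begin{equation}\label{eq:ghost}
0\le Z(E)-\frac1{|\Aut E|}\le\frac2{t(E)}\sum_{0\ne x\in\fk}\Pr(x\in\fn_\cF).
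\end{equation}

\section{Results for every $n$}\label{sec:all}

\subsection{Proof of Theorem~\ref{thm:bounds}}
By \eqref{eq:nu} we have $|L|/|U_L|\le(1-1/q)\,q^{\nu(n)+\delta}$. The upper bound now follows from Theorem~\ref{thm:formula}, inequality \eqref{eq:ZY} and Lemma~\ref{lem:count}.

The lower bound is a block count of the kind used by Higman. Let $Q$ be the normal subgroup of $U_n$ consisting of the block unitriangular matrices with blocks $m_1,\dots,m_4$. It has at least $q^{\sum m_im_{i+1}}$ linear characters, and these are permuted by $U_n/Q$. Different orbits lie under different irreducible characters of $U_n$. Hence
\[\log_qk(U_n(q))\ge\sum_im_im_{i+1}-\sum_i\binom{m_i}2.\]
For $n=6d+e$, start from $m=(d,2d,2d,d)$. According as $e=0,1,\dots,5$, add the vector $0000$, $0100$, $0110$, $1110$, $1111$ or $1211$. By \eqref{eq:nu}, the right side is then $\nu(n)$. \qed

\subsection{Proof of Theorem~\ref{thm:lead}}
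Fix $n$. We must show that $\sum_EZ(E)=q^{-\delta}(K_n+O_n(1/q))$.

An exceptional summand has $O_n(1)$ possibilities and contributes $q-1$ to $t(E)$. A homogeneous tube of degree $f$ has $O_n(q^f)$ possibilities, and each summand in it contributes $q^f-1$. By \eqref{eq:ZY}, we may therefore assume that $E$ has exactly $\delta$ exceptional summands, and that its homogeneous summands lie in distinct tubes. By Lemma~\ref{lem:flags}(b), we may also assume that $\fk(E')$ is a parabolic nilradical for every equivalent bundle $E'$ that lies in a window. In particular $\fk=\bigoplus_b\fk_b$. Lemma~\ref{lem:single} with $g=0$ then shows that the homogeneous summands have no nonzero nilpotent endomorphisms, so they are simple.

We claim that all summands have the same slope. If not, there is a homogeneous summand $Y$ and a summand $X$ of a different slope. Choose a window in which these slopes differ by $g\le\frac12$. By Lemma~\ref{lem:half}, the bundle $X$ must be a line bundle, of weight $b$ say. Since this applies to every such pair, all the other summands share one slope. Their total rank is $6d$, where $d=d_b-1$. Then $\fk=\fk_b$ has dimension $gd$, which lies strictly between $0$ and $d$. But a nonzero nilradical in $\mathfrak{gl}_{d+1}$ has dimension at least $d$. This proves the claim.

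Suppose that $\fk\ne0$. Then $\fk$ is the radical of $\End X$, where $X$ is the exceptional summand. By Lemma~\ref{lem:single} it is spanned by maps $X\to\cL_b\to X$. So $\cL_b$ is both the top and the socle of $X$, and $\dim\fk=1$. Also $X$ has length $6j+1$ with $j\ge1$, and $\dim X|_b=j+1$. A one-dimensional nilradical forces $d_b=2$, so $E=X$ and $n=7$. For $n=7$ there is exactly one such $E$. It has $|\Aut E|=q(q-1)$ and $Z(E)=1/(q-1)$, so it adds $1$ to $K_7$.

Finally, suppose that $\fk=0$, so that $Z(E)=1/t(E)$. For a fixed slope, the homogeneous part of $E$ runs over the reduced effective divisors of a fixed degree $j$ on $\PP^1\setminus\{0,1,\infty\}$. The sum of $1/t$ over these divisors is $1+O_n(1/q)$. If $\delta=0$, the window contains $n/6$ admissible slopes, as required.

If $\delta=1$, we must count the pairs $(X,j)$, where $X$ is exceptional of length less than $p$. Lengthening $X$ by $jp$ identifies these pairs with the indecomposables of type $\dd$ in the window. By (B3), these correspond to the classes of type $\dd$ with $\chi=1$ and slope in the window. By \eqref{eq:RR}, we have $\chi=1$ exactly when each of the other two flags has step dimensions differing by at most one. There are $6/\gcd(n,6)$ such choices of dimensions, and each gives $n$ classes with degree in $[0,6n)$. The shift permutes the classes with $\chi=1$, so a single window contains $n/\gcd(n,6)$ of them. \qed

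\section{The asymptotic formula}\label{sec:main}

Throughout this section $n$ is large, bundles have type $\dd$, and all estimates are uniform in $q$. Call $E$ \emph{light} if $h(E)\le n/100$. We show that light bundles dominate both the sum in Theorem~\ref{thm:formula} and the mass of all bundles.

\subsection{Light bundles}
Let $\omega(E)$ be the difference between the largest and smallest slopes of $E$. Apply \eqref{eq:hom} to the morphisms out of a summand of least slope, and to those into a summand of greatest slope. Adding the two estimates gives
\begin{equation}\label{eq:spread}
h(E)\ge n\bigl(\omega(E)/12-C\bigr).
\end{equation}
We also need the following observation:
\begin{equation}\label{eq:few}
\text{if $\omega(E)\le C$ and all $m_X\le n^{3/5}$, then $E$ has $O(n^{9/10})$ exceptional summands.}
\end{equation}
Indeed, only $O(n^{1/5})$ exceptional indecomposables of rank at most $n^{1/10}$ are available, and at most $n^{9/10}$ summands have larger rank.

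\begin{lem}\label{lem:light}
If $E$ is light, then $\omega(E)<\frac12$ and $\bigl|Z(E)-1/|\Aut E|\bigr|\le q^{-cn}/t(E)$. Equivalent light bundles differ by a common shift.
\end{lem}

\begin{proof}
By \eqref{eq:spread} and $\binom{m_X}2\le h(E)$, the hypotheses of \eqref{eq:few} hold. So \eqref{eq:hom} gives, for every summand $X$,
\[\sum_Y\rk Y\,|\mu Y-\mu X|\le6h(E)+O(n^{9/10})\le n/10,\]
where $Y$ runs over the summands. By the triangle inequality, $\omega(E)\le\frac15$. Two equivalent light bundles can be shifted so that they share a slope. They then lie in one window, and so are isomorphic. Finally, Lemma~\ref{lem:prob} gives $\Pr(x\in\fn_\cF)\le q^{-n/20}$ for $0\ne x\in\fk$. Now use \eqref{eq:ghost}.
\end{proof}

\subsection{The remaining bundles}

\begin{lem}\label{lem:heavy}
If $E$ lies in a window and is not equivalent to a light bundle, then $Z(E)\le q^{-cn}/t(E)$.
\end{lem}

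\begin{proof}
We are free to change the window, since this changes neither $Z(E)$ nor $t(E)$.

\emph{Case 1: some summand has multiplicity $m>n^{3/5}$.} Then $1+\fk$ maps onto $U_m(q^f)$ for some $f$. By Theorem~\ref{thm:bounds}, the proportion of commuting pairs in $U_m(q^f)$ is at most $q^{-m^2/3}$. Hence
\[\Comm(\fk\cap\fn_\cF)\le|\fk\cap\fn_\cF|\,\Comm(\fk)^{1/2}\le|\fk\cap\fn_\cF|\,|\fk|\,q^{-m^2/6}.\]
By \eqref{eq:ZY} and Lemma~\ref{lem:flags}(a), we get $t(E)Z(E)\le n!\,q^{-m^2/6}\le q^{-n}$.

In the other two cases \eqref{eq:few} applies. In particular, some summand has rank at least two. For each such summand $X$, put
\[\sigma(X)=\sum_Y\rk Y\,\|\mu Y-\mu X\|,\]
where $Y$ runs over the summands and $\|\cdot\|$ is the distance to the nearest integer.

\emph{Case 2: $\sigma(X)\ge n/10$ for some $X$.} Use the window centred at $\mu X$. Sum Lemma~\ref{lem:half} over the summands $Y$ with $\mu Y\ne\mu X$. This gives
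\[
\sum_b\bigl(\dim\pr_b\fk-\dim\fk_b\bigr)\ge\dim\fk-\sum_b\dim\fk_b
\ge\rk X\Bigl(\frac n{120}-O(n^{9/10})\Bigr)\ge\frac n{120}.
\]
So $Y(\fk)\le q^{-cn}$ by Lemma~\ref{lem:flags}(c), and we conclude by \eqref{eq:ZY}.

\emph{Case 3: $\sigma(X)<n/10$ for all $X$.} Centre the window at the slope of one such summand. By the triangle inequality, the slopes of all summands of rank at least two are within $\frac15$ of the centre. Since $E$ is not light, we can choose $b$ with $\dim\pr_b\fk\ge n/600$. Let $\cL_b$ be the line bundle of weight $b$ in the window.

Every element of $\fk_b$ is a sum of maps $E\to\cL_b\to E$. For components between summands of rank at least two, this is Lemma~\ref{lem:single}. For a component whose source or target is a line bundle, it holds because that line bundle must be $\cL_b$. So $\fk_b$ is contained in a space of $w\times w'$ matrices, where $w=\hom(\cL_b,E)$ and $w'=\hom(E,\cL_b)$. By \eqref{eq:hom} and \eqref{eq:few},
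\[
w+w'\le\frac16\sum_Y\rk Y\,|\mu Y-\mu\cL_b|+O(n^{9/10})
\le\frac16\Bigl(\frac n2+\frac n{10}\Bigr)+O(n^{9/10})\le\frac23\,d_b .
\]
At most $4q^{\rho(w+w'-\rho)}$ matrices of size $w\times w'$ have rank $\rho$. So Lemma~\ref{lem:prob} gives
\[
\eta:=\sum_{0\ne x\in\fk_b}\Pr(x\in\fn_\cF)\le16\sum_{\rho\ge1}\bigl(d_b\,q^{-d_b/3}\bigr)^\rho\le q^{-n/20}.
\]
Now $\EE\,|\fk_b\cap\fn_\cF|^2\le1+2|\fk_b|\,\eta$. Hence $Y(\fk)^2\le q^{-n/600}+2\eta$ by Lemma~\ref{lem:flags}(c), and we again conclude by \eqref{eq:ZY}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\mathcal M$ be the sum of $1/|\Aut E|$ over all bundles of type $\dd$, taken up to a common shift. Let $\mathcal M_0$ be the part of this sum that comes from light bundles. Lemmas~\ref{lem:count}, \ref{lem:light} and~\ref{lem:heavy} give
\[\Bigl|\sum_{E\text{ in }I}Z(E)-\mathcal M_0\Bigr|\le e^{5n^{2/3}}q^{-cn}.\]
If $E$ is not light and $j\le\omega(E)<j+1$, then \eqref{eq:spread} implies $h(E)\ge c(j+1)n$. After a shift, the slopes of $E$ lie in $[0,j+2)$. Since $|\Aut E|\ge t(E)q^{h(E)}$, Lemma~\ref{lem:count} gives
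\[0\le\mathcal M-\mathcal M_0\le\sum_{j\ge0}e^{5(j+2)n^{2/3}}q^{-c(j+1)n}.\]
For large $n$, both errors are at most $q^{-cn}$ with a smaller $c$.

It remains to compute $\mathcal M$. By the Siegel mass formula \cite{DRa}, the vector bundles of rank $n$ and any fixed degree on $\PP^1$ satisfy
\[
\sum_\cV\frac1{|\Aut\cV|}=\frac{q^{1-n^2}}{q-1}\prod_{i=2}^n\frac1{(1-q^{-i})(1-q^{1-i})}
=\frac1{|GL_n(q)|}\prod_{i=1}^{n-1}\frac1{1-q^{-i}} .
\]
The three flags can be chosen in $\gamma_2(n)\gamma_3(n)\,|GL_n(q)|/|P|$ ways. For each choice of step dimensions, the range $0\le\deg E<6n$ allows $n$ values of $\deg\cV$. This range contains six shifts of every bundle. Therefore
\[
\mathcal M=\frac n6\cdot\frac{\gamma_2(n)\gamma_3(n)}{|P|}\prod_{i=1}^{n-1}\frac1{1-q^{-i}}=\frac{|U_L|}{|L|}\,\Phi_n(q),
\]
where we used $|P|=|U_n|\,|L|/|U_L|$. Since $|L|/|U_L|\le q^{\nu(n)+1}$, the result follows from Theorem~\ref{thm:formula}. \qed

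\section{Final remarks}\label{sec:final}

\subsection{}\label{ss:history}
The constant $1/4$ in Higman's upper bound was lowered to $1/6$ in \cite{VA1}. Soffer lowered it again, to $7/44$ in the version of \cite{Sof} quoted in \cite[\S7.4]{PS}, where the conjecture that $1/12$ is correct is recorded. Lower bounds of degree $\nu(n)$ appear in \cite{VA2} and \cite{Lim}. Lim's bound is $K_n(q-1)^{\nu(n)}$, and comes from $3$-noncrossing set partitions. His count of extremal partitions has the same exception at $n=7$ that appears in our proof.

\subsection{}\label{ss:open}
Conjecture~\ref{conj} remains open, and Pak and Soffer expect it to fail for $n\ge59$. Theorem~\ref{thm:main} shows that for large $n$ any failure is confined to terms of order at most $q^{\nu(n)-cn}$. In Theorem~\ref{thm:formula}, the obstacle is the set of flags with $\fh\cap\fn_\cF\ne0$. We can bound their contribution, but we cannot evaluate it. We have not tried to optimize $c$ or $n_0$.

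\subsection{}
The tables in \cite{PS} give an independent check. Their leading coefficients agree with Theorem~\ref{thm:lead} for all $n\le16$. For $n=12$, $15$ and $16$, the polynomials $k(U_n(q))$ begin with
\[2q^{18}+24q^{17},\qquad5q^{26}+50q^{25},\qquad8q^{29}+56q^{28}.\]
These are also the first two terms of the expansions of $\Phi_{12}$, $\Phi_{15}$ and $\Phi_{16}$.

\subsection{}
The special role of six blocks has a history. A parabolic subgroup of $GL_n$ has finitely many orbits on its nilradical exactly when it has at most five blocks \cite{HR}. The case of six blocks is tame and is governed by a tubular algebra \cite{DR}. Weighted projective lines of type $(2,3,p)$ were related to nilpotent operators in \cite{KLM}. The proof of Lemma~\ref{lem:graded} adapts Langton's elementary modifications \cite{Lan}, and the statement is analogous to Kahn's description of reflexive modules on simple elliptic singularities \cite{Kahn}. The inequality on indegrees used in Lemma~\ref{lem:flags} is the easy half of Landau's theorem on tournaments.

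\end{document}
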